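# Symplectic capacities do not recognize convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct continuum many open convex domains in $\mathbb R^{2n}$, arbitrarily $C^\infty$-close to a ball, such that all generalized symplectic capacities agree on them and none of them embeds symplectically into another. In these dimensions this gives negative answers to the recognition question of Cieliebak, Hofer, Latschev, and Schlenk for convex domains, and to Usher's question whether the symplectic Banach–Mazur distances are nondegenerate.

We also show that no countable set of Borel measurable numerical invariants classifies open convex domains up to symplectomorphism.

**Contents**

1. Introduction and main results
2. Proofs of the main results
3. Proof of Lemma 7
4. Proof of Lemma 8
5. The hypothesis on the dimension

Appendix A. Straightening a symplectomorphism along a line

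Appendix B. The homology of a Hamiltonian

## 1. Introduction and main results

This article studies the extent to which symplectic capacities determine an open convex set. We equip the open subsets of $\mathbb R^{2n}=\mathbb C^n$ with the standard form $\omega_{\rm st}$. By a *convex domain* we mean a nonempty, bounded, open, convex set. We write $aU:=\{az\mid z\in U\}$.

**Definition 1** (generalized capacity). A *generalized capacity* assigns to every convex domain $U\subseteq\mathbb C^n$ a number $c(U)\in[0,\infty]$, subject to two conditions.

1. **(monotonicity)** If a symplectomorphism of $\mathbb C^n$ maps $U$ into $V$, then $c(U)\le c(V)$.
2. **(conformality)** We have $c(aU)=a^2c(U)$ for every $a>0$.

**Remark** (other categories). Every generalized capacity on the category of all symplectic $2n$-manifolds and symplectic embeddings restricts to such a map. In particular, the definition covers all embedding capacities. ◇

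K. Cieliebak, H. Hofer, J. Latschev, and F. Schlenk asked the following about objects $U,V$ of a symplectic category.

**Question 2** ([CHLS07], Questions 1 and 2).

(a) *If $c(U)\le c(V)$ for all generalized capacities $c$, does $U$ embed symplectically into $V$?*

(b) *If $c(U)=c(V)$ for all generalized capacities $c$, are $U$ and $V$ symplectomorphic?*

If (b) has a positive answer, the capacities are said to *recognize* the objects.

There is also a metric version of (b). Following a proposal of Ostrover and Polterovich, M. Usher [Ush22] defined a coarse and a fine symplectic Banach–Mazur distance, which we normalize logarithmically. They are pseudometrics on the bounded open sets $U$ with $a\overline U\subseteq U$ for all $a\in(0,1)$. The fine distance dominates the coarse one. It vanishes if for every $a>1$ there is a symplectomorphism $\psi$ of $\mathbb C^n$ with
$$a^{-1}V\subseteq\psi(U)\subseteq aV, \tag{1}$$
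and likewise with $U$ and $V$ interchanged.

**Question 3** ([Ush22], Section 1.1). *Are two such sets symplectomorphic if their coarse, or their fine, distance vanishes?*

Capacities recognize ellipsoids, and polydiscs in $\mathbb R^4$ [CHLS07]. Y. Guggisberg and F. Ziltener [GZ22] proved recognition for compact, 1-connected, exact manifolds that have a boundary component of negative helicity. This hypothesis excludes convex sets. They also gave counterexamples in two other categories. One consists of two slit shells that are not diffeomorphic. The other is the pair of compact domains of Eliashberg and Hofer [EH96], whose interiors are symplectomorphic. Kerman and Liang [KL21] showed that one particular collection, the Gutt–Hutchings capacities together with the volume, does not recognize star-shaped domains.

Question 2(a) has a positive answer for embeddings of open concave into convex toric domains in $\mathbb R^4$ [CG19]. In any dimension, a star-shaped $U$ embeds into $V$ if its dilates $aU$, $a<1$, admit embeddings that depend smoothly on $a$ [PV15].

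To our knowledge, Questions 2 and 3 were open for convex domains in every dimension greater than two. Our first main result settles them in dimension at least six.

**Theorem 4** (failure of recognition). *Let $n\ge3$. There is a set of continuum many convex domains in $\mathbb R^{2n}$, with smooth, positively curved boundaries, such that any two distinct members $U,V$ have the following properties.*

(i) *For every $a>1$ there is a compactly supported Hamiltonian diffeomorphism $\psi$ satisfying (1). In particular, $c(U)=c(V)$ for every generalized capacity $c$.*

(ii) *There is no symplectic embedding of $U$ into $V$.*

*The domains can be chosen in any given $C^\infty$-neighborhood of a round ball.*

Thus both parts of Question 2 and both versions of Question 3 have negative answers.

The second main result shows that giving up monotonicity and conformality does not restore recognition. Let $M:=\mathbb{CP}^{n-1}$, equipped with the Fubini–Study form for which a line has area 1. For a smooth function $F:M\to(0,\infty)$ we define
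$$X_F:=\{0\}\cup\big\{z\in\mathbb C^n\setminus\{0\}\ \big|\ \pi|z|^2<F([z])\big\}.$$
If $F$ is $C^2$-close to 1, this is a convex domain with smooth, positively curved boundary.

**Theorem 5** (no complete Borel invariant). *Let $n\ge3$, let $\mathcal U\subseteq C^\infty(M,(0,\infty))$ be an open neighborhood of 1, and let $\mathcal I$ be a Borel map from $\mathcal U$ to a Polish space, for example $\mathbb R^{\mathbb N}$. Assume that $\mathcal I(F)=\mathcal I(G)$ whenever $X_F$ and $X_G$ are symplectomorphic. Then $\mathcal I$ is constant on a set of continuum many functions $F$, such that none of the domains $X_F$ embeds symplectically into another.*

Both theorems come from one family of domains. We denote by $\mathbb Z_2$ the ring of 2-adic integers. Each $\theta\in\mathbb Z_2$ has a unique expansion $\sum_{j\ge0}\theta_j2^j$ with *digits* $\theta_j\in\{0,1\}$.

**Proposition 6** (2-adic family). *Let $n$ and $\mathcal U$ be as in Theorem 5. There is a continuous map $\mathbb Z_2\ni\theta\mapsto F_\theta\in\mathcal U$, such that the domains $X_\theta:=X_{F_\theta}$ satisfy the following.*

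(i) *If $\theta$ and $\theta'$ differ in only finitely many digits, then a compactly supported Hamiltonian diffeomorphism of $\mathbb C^n$ maps $X_\theta$ onto $X_{\theta'}$.*

(ii) *If $X_\theta$ embeds symplectically into $X_{\theta'}$, then $\theta$ lies in the field $\mathbb Q(\theta')$.*

**Example** (a pair of domains). The numbers $17$ and $-7$ have square roots in $\mathbb Z_2$. Each of the domains $X_{\sqrt{17}}$ and $X_{\sqrt{-7}}$ is a $C^\infty$-limit of Hamiltonian images of the other, and neither embeds into the other.

Here is an outline of the proof of Proposition 6. We construct $F_\theta$ with a decreasing sequence of sublevel sets, whose first homology groups map onto the lattices
$$\Lambda^\theta_k:=\{(x,y)\in\mathbb Z^2\mid y\equiv\theta x \bmod 2^k\},\qquad k\ge0. \tag{2}$$
Any finite number of the lattices for $\theta$ is carried to those for $\theta'$ by an integer shear. The main step is to realize these shears by Hamiltonian diffeomorphisms of $M$ that match $F_\theta$ with $F_{\theta'}$ up to an arbitrarily small error. In contrast, an embedding of the whole open domain $X_\theta$ into $X_{\theta'}$ produces a single integer matrix that maps $\Lambda_k^{\theta'}$ into $\Lambda_k^\theta$ for all $k$. We place the construction near $\mathbb{RP}^2\subseteq M$, which forces this matrix to be nonzero. It then gives an algebraic relation between $\theta$ and $\theta'$.

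Several ingredients are classical.

- Taking limits of successive conjugates is the method of Anosov and Katok [AK70].
- Objects that agree at every finite stage but not in the limit are familiar in homotopy theory [Wil76]. Lattices such as (2) come from the theory of torsion-free abelian groups of rank two.
- The obstruction is a form of symplectic homology [FH94], in the finite-dimensional spirit of [Tra94]. Symplectic homology was used to read boundary data from the interior in [CFHW96], and for domains of the form $X_F$ in [Hut24]. We construct the version we need, with integer coefficients, directly.

### Organization of the article

Section 2 reduces the main results to two lemmas, a construction and an obstruction. These are proved in Sections 3 and 4. Section 5 discusses the hypothesis $n\ge3$. The appendices supply an isotopy lemma and the variational background.

## 2. Proofs of the main results

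Homology is singular homology with integer coefficients. The construction is contained in the following lemma.

**Lemma 7** (key lemma, tower of symmetries). *Let $n\ge3$. There are smooth functions $\beta_k:M\to[0,1]$, $k\ge-1$, and Hamiltonian diffeomorphisms $T_k$ of $M$, $k\ge0$, with the following properties, where $V_k:=\{\beta_k>\frac12\}$.*

(i) *The number $\frac12$ is a regular value of $\beta_k$, the set $V_k$ is nonempty and connected, and $\beta_k=1$ on the support of $\beta_{k+1}$.*

(ii) *We have $\beta_j\circ T_k=\beta_j$ for all $j\le k$.*

(iii) *The set $V_{-1}$ is a tubular neighborhood of $\mathbb{RP}^2\subseteq\mathbb{CP}^2\subseteq M$.*

(iv) *There is an identification $H_1(V_0)=\mathbb Z^2$ for which the map to $H_1(V_{-1})=\mathbb Z/2\mathbb Z$ is $(x,y)\mapsto x\bmod2$. For $k\ge0$, the image of $H_1(V_k)$ in $H_1(V_0)$ is $\mathbb Z\oplus2^k\mathbb Z$, and $T_k$ acts on $H_1(V_0)$ by $(x,y)\mapsto(x,y+2^kx)$.*

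To state the obstruction, we define
$$\Sigma_F^t:=\{z\in S^{2n-1}\mid F([z])<t\}.$$
The circle acts on this set by scalar multiplication. For any space or pair with a circle action, $\Delta:H_*\to H_{*+1}$ denotes the cross product with $[S^1]$ followed by the action map. We denote by $\mathcal R_F$ the set of regular values of $F$ in $(\frac12,\frac32)$. It is open.

**Lemma 8** (transfer). *There is a $C^2$-neighborhood $\mathcal V\subseteq C^\infty(M,(0,\infty))$ of 1 with the following property. Let $F,G\in\mathcal V$, and assume that $X_F$ embeds symplectically into $X_G$. Then there are degree-preserving homomorphisms*
$$\Phi_t:H_*(\Sigma_G^t)\to H_*(\Sigma_F^t),\qquad t\in\mathcal R_F\cap\mathcal R_G,$$
*that commute with $\Delta$ and with the maps induced by inclusion for $t\le t'$. If $\Sigma_F^t$ and $\Sigma_G^t$ are nonempty and connected, then $\Phi_t$ is an isomorphism in degree 0.*

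*Proof of Proposition 6.* We may assume that $\mathcal U\subseteq\mathcal V$ and that all functions in $\mathcal U$ take values in $(\frac12,\frac32)$. We define
$$\Psi_k^\theta:=T_0^{\theta_0}\circ\dots\circ T_{k-1}^{\theta_{k-1}},\qquad \beta_k^\theta:=\beta_k\circ(\Psi_k^\theta)^{-1},\qquad V_k^\theta:=\Psi_k^\theta(V_k),$$
where $\Psi^\theta_k:=\mathrm{id}$ for $k\le0$. By Lemma 7(ii),
$$\beta_k^\theta=\beta_k\circ(\Psi_l^\theta)^{-1}\quad\text{for all }l\ge k. \tag{3}$$
In particular, $\beta_k^\theta=1$ on the support of $\beta_{k+1}^\theta$.

The function $\beta_k^\theta$ depends only on finitely many digits of $\theta$. Hence, if the numbers $\varepsilon_k>0$ are small enough, the series
$$F_\theta:=1-\sum_{k\ge-1}\varepsilon_k\beta_k^\theta$$
converges in $C^\infty$, uniformly in $\theta$, and defines a continuous map $\mathbb Z_2\to\mathcal U$.

We prove (i). Assume that $\theta_j=\theta'_j$ for $j\ge l$, and set $\psi:=\Psi_l^{\theta'}\circ(\Psi_l^\theta)^{-1}$. Then $\Psi_k^{\theta'}=\psi\circ\Psi_k^\theta$ for $k\ge l$. By (3) it follows that $F_{\theta'}=F_\theta\circ\psi^{-1}$.

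Let $h_u$ be a time-dependent Hamiltonian generating $\psi$. Choose a smooth function $\chi$ with compact support in $(0,\infty)$, such that $\chi(r)=r$ on $[\frac12,\frac32]$. The Hamiltonian $\chi(\pi|z|^2)h_u([z])$ is invariant under the circle action, so its flow preserves $|z|$. On the spheres $\pi|z|^2=r\in[\frac12,\frac32]$ this flow covers the flow of $h_u$. Its time-one map therefore sends $X_\theta$ onto $X_{\theta'}$. This proves (i).

We prove (ii). Set $t_k:=1-\sum_{j<k}\varepsilon_j-\varepsilon_k/2$. Where $0<\beta_k^\theta<1$, we have $F_\theta-t_k=\varepsilon_k(\frac12-\beta_k^\theta)$. Where $\beta_k^\theta=1$ we have $F_\theta<t_k$, and where $\beta_k^\theta=0$ we have $F_\theta>t_k$. Hence
$$t_k\in\mathcal R_{F_\theta},\qquad\{F_\theta<t_k\}=V_k^\theta.$$
For $k=-1,0$ we have $V_k^\theta=V_k$. By Lemma 7(iv), for $k\ge0$ the image of $H_1(V_k^\theta)$ in $H_1(V_0)$ is the lattice $\Lambda_k^\theta$ of (2).

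Assume that $X_\theta$ embeds into $X_{\theta'}$, and let $\Phi_t$ be as in Lemma 8. If $V\subseteq M$ is open and connected, with preimage $\Sigma\subseteq S^{2n-1}$, then the homotopy sequence of the circle bundle gives $H_1(V)=H_1(\Sigma)/\Delta H_0(\Sigma)$. The maps $\Phi_{t_k}$ therefore descend to homomorphisms
$$\phi_k:H_1(V_k^{\theta'})\to H_1(V_k^\theta),\qquad k\ge-1,$$
that commute with the maps induced by inclusion.

**Claim.** *The map $\phi_{-1}$ is the identity of $\mathbb Z/2\mathbb Z$.*

*Proof of the Claim.* The preimage $\Sigma$ of $V_{-1}$ deformation retracts to the set $\{e^{is}x\mid s\in\mathbb R,\ x\in S^2\subseteq\mathbb R^3\}$. The map $z\mapsto\sum z_j^2$ fibers this set over the circle with fiber $S^2$, and has degree 2 on each orbit. Hence $H_1(\Sigma)=\mathbb Z$ and $\Delta[\mathrm{pt}]=2$. By Lemma 8 we have $\Phi_{t_{-1}}[\mathrm{pt}]=\pm[\mathrm{pt}]$. Since $\Phi_{t_{-1}}$ commutes with $\Delta$, it acts on $H_1(\Sigma)$ by $\pm1$. This proves the Claim. ∎

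We write $\phi_0(x,y)=(m_1x+m_2y,\ m_3x+m_4y)$ with $m_i\in\mathbb Z$. By the Claim and Lemma 7(iv), $m_1$ is odd and $m_2$ is even. Since $\phi_0(\Lambda_k^{\theta'})\subseteq\Lambda_k^\theta$, we have
$$m_3+m_4\theta'\equiv\theta\,(m_1+m_2\theta')\mod 2^k$$
for every $k$. The two sides are therefore equal in $\mathbb Z_2$. The number $m_1+m_2\theta'$ is odd, hence nonzero. It follows that $\theta\in\mathbb Q(\theta')$. This proves Proposition 6. ∎

We will use that every subset $Y\subseteq\mathbb Z_2$ of cardinality $2^{\aleph_0}$ contains a set $\Theta$ of the same cardinality that is algebraically independent over $\mathbb Q$. Indeed, if $\Theta\subseteq Y$ is a maximal independent set, then every element of $Y$ is algebraic over $\mathbb Q(\Theta)$, so $|Y|\le\max\{|\Theta|,\aleph_0\}$. By Proposition 6(ii), none of the domains $X_\theta$, $\theta\in\Theta$, embeds into another.

*Proof of Theorem 4.* We take $\mathcal U$ small and $Y:=\mathbb Z_2$. The domains $X_\theta$, $\theta\in\Theta$, satisfy (ii).

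To prove (i), fix $\theta,\theta'$. Let $\theta^{(l)}$ have the first $l$ digits of $\theta'$ and the remaining digits of $\theta$. By Proposition 6(i), $X_{\theta^{(l)}}$ is the image of $X_\theta$ under a compactly supported Hamiltonian diffeomorphism. Moreover, $F_{\theta^{(l)}}\to F_{\theta'}$ in $C^\infty$ as $l\to\infty$. This gives (1).

It follows that $c(X_\theta)\le a^2c(X_{\theta'})$ for every generalized capacity $c$ and every $a>1$. Letting $a\to1$ and interchanging $\theta$ and $\theta'$, we obtain equality. This proves Theorem 4. ∎

*Proof of Theorem 5.* The digits $\theta_j$ are independent random variables for the Haar probability measure on $\mathbb Z_2$. By Proposition 6(i), the Borel map $\theta\mapsto\mathcal I(F_\theta)$ is unchanged when finitely many digits are altered. By Kolmogorov's zero-one law it is constant on a Borel set $Y$ of measure 1. Such a set has cardinality $2^{\aleph_0}$. The functions $F_\theta$, with $\theta\in\Theta\subseteq Y$ as above, have the required property. This proves Theorem 5. ∎

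## 3. Proof of Lemma 7

We prove Lemma 7 by an induction that reproduces the following structure inside itself. Paths are concatenated from left to right.

**Definition 9** (twist). A *twist* is a tuple $(W,T,O,\gamma,\zeta)$, where:

- $W$ is a connected, exact symplectic manifold without boundary, of dimension $2m\ge4$, whose tangent bundle is symplectically trivial.
- $T$ is a symplectomorphism of $W$, and $O\subseteq W$ is a connected open set, with a base point $*$, on which $T$ is the identity.
- $\gamma,\zeta\in\pi_1(W,*)$, the class $\zeta$ is represented by a loop in $O$, and $T_*\gamma=\zeta\gamma$.

**Remarks** (twist). The base point may be moved along any path in $O$. Since $T_*\zeta=\zeta$, the tuple $(W,T^2,O,\gamma,\zeta^2)$ is again a twist. ◇

**Lemma 10** (induction step). *Let $(W,T,O,\gamma,\zeta)$ be a twist. There are a compactly supported Hamiltonian diffeomorphism $\psi$ of $W$ and a compactly supported smooth function $\beta:W\to[0,1]$, such that $T':=\psi\circ T$ and $W':=\operatorname{Int}\{\beta=1\}$ satisfy the following.*

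(i) *We have $\beta\circ T'=\beta$. The number $\frac12$ is a regular value of $\beta$, and the inclusion $W'\subseteq\{\beta>\frac12\}$ is a homotopy equivalence.*

(ii) *There is a twist $(W',T'|_{W'},O',\gamma',\zeta')$, such that $[\gamma'],[\zeta']$ form a basis of $H_1(W')\cong\mathbb Z^2$ and are mapped to $[\gamma],[\zeta]\in H_1(W)$.*

*Proof of Lemma 7.* Let $\beta_{-1}$ be a cutoff function of the distance to $\mathbb{RP}^2$ that equals 1 near $\mathbb{RP}^2$, has $\frac12$ as a regular value, and satisfies (iii). Let $W\subseteq\{\beta_{-1}=1\}$ be an open tubular neighborhood in $M$ of the circle $\mathbb{RP}^1$, and let $\gamma$ generate $\pi_1(W)$. Since $W$ is homotopy equivalent to a circle and $\dim M\ge4$, the tuple $(W,\mathrm{id},W,\gamma,1)$ is a twist.

Applying Lemma 10 to it, we obtain $\psi_0$, $\beta_0$, and a twist $(W_0,T_0,O_0,\gamma_0,\zeta_0)$ with $T_0=\psi_0$. Inductively, we apply Lemma 10 to $(W_k,T_k^2,O_k,\gamma_k,\zeta_k^2)$. This yields $\psi_{k+1}$, $\beta_{k+1}$, and the next twist. We extend $\beta_k$ by zero and $\psi_k$ by the identity to $M$. Then
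$$T_{k+1}=\psi_{k+1}\circ T_k^2$$
is a Hamiltonian diffeomorphism of $M$.

Statement (i) holds by construction. For $j\le k$ the function $\beta_j$ equals 1 on $W_k$, so $\psi_{k+1}$ preserves it. Statement (ii) follows by induction, using Lemma 10(i).

We identify $H_1(V_0)$ with $\mathbb Z^2$ using the basis $[\gamma_0],[\zeta_0]$. These classes are mapped to $[\mathbb{RP}^1]$ and $0$ in $H_1(V_{-1})$. The classes $[\gamma_k],[\zeta_k]$ are mapped to $(1,0),(0,2^k)\in H_1(V_0)$. The map $T_0$ acts by $(x,y)\mapsto(x,y+x)$. Since $\psi_{k+1}$ is isotopic to the identity within $V_0$, the maps $T_{k+1}$ and $T_k^2$ act in the same way on $H_1(V_0)$. This proves (iv) and Lemma 7. ∎

The proof of Lemma 10 uses the following instance of the h-principle for isotropic curves (compare [EM02]). We prove it in Appendix A. A symplectic trivialization of the tangent bundle allows us to view the differential of a symplectomorphism as a map to $\mathrm{Sp}(2m)$.

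**Lemma 11** (straightening). *Let $(N,d\lambda)$ be a symplectic manifold without boundary, of dimension $2m\ge4$, with symplectically trivialized tangent bundle. Let $\alpha:\mathbb R\to N$ be a proper embedding, and let $S$ be a symplectomorphism of $N$ that is the identity near $\alpha(\{|q|\ge1\})$. Assume that:*

(a) *$S\circ\alpha$ is homotopic to $\alpha$ relative to $\{|q|\ge1\}$.*

(b) *$\int_\alpha(S^*\lambda-\lambda)=0$.*

(c) *The loop $dS\circ\alpha$ in $\mathrm{Sp}(2m)$ is contractible.*

*Then some compactly supported Hamiltonian diffeomorphism of $N$ agrees with $S$ near $\alpha(\mathbb R)$.*

**Remark 12** (coils). Suppose that an embedded curve meets a Darboux chart with coordinates $x_1,y_1,x_2,y_2,\dots$ in the $x_1$-axis. Let $b$ be a small bump function and $s,s'\in[-1,1]$. We may replace the axis by
$$x_1\mapsto\big(x_1,\ 0,\ s\,b(x_1)\cos lx_1,\ s'b(x_1)\sin lx_1,\ 0,\dots,0\big).$$
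The curve remains embedded and stays in its homotopy class. The integral of $\lambda$ along it changes by $ss'A_l$, where $A_l=\frac l2\int b^2+O(1)$. For large $l$ this realizes every change in a given bounded range. ◇

*Proof of Lemma 10.* We fix a primitive $\lambda$ of the symplectic form and a symplectic trivialization of $TW$. We define
$$A:=\int_\gamma(T^*\lambda-\lambda),\qquad\mu:=(dT)_*\gamma\in\pi_1(\mathrm{Sp}(2m))=\mathbb Z.$$

**Step 1: two circles.** Choose an embedded circle $C\subseteq O$ through $*$ that represents $\zeta$. By Remark 12 we may assume that $\int_C\lambda=A$. By the isotropic neighborhood theorem, a neighborhood $Z\subseteq O$ of $C$ has coordinates
$$(q,p,z)\in\mathbb R/\mathbb Z\times\mathbb R\times\mathbb C^{m-1},$$
in which the symplectic form is $dp\wedge dq+\omega_{\rm st}$, the circle $C$ is $q\mapsto(q,0,0)$, and $*$ is the origin.

Comparing the coordinate frame with the trivialization gives a map $B:Z\to\mathrm{Sp}(2m)$. For $l\in\mathbb Z$, the symplectic coordinate change
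$$(q,p,z)\mapsto\big(q,\ p-l\pi|z_1|^2,\ e^{2\pi ilq}z_1,\ z_2,\dots,z_{m-1}\big)$$
alters the class of the loop $B|_C$ by $\pm l$. We may thus assume that this class is $\mu$.

Choose an embedded circle $\Gamma$ representing $\gamma$ that meets $C$ only at $*$ and runs along the $p$-axis near $*$, in the positive direction. Let $r:=\sqrt{p^2+|z|^2}$. After shrinking $Z$, we have $Z=\{r<5\eta\}$ for some $\eta>0$, and $\Gamma\cap Z$ is the $p$-axis in $Z$. We define
$$K:=\{r\le2\eta\},\qquad x_\pm:=(0,\pm2\eta,0).$$
Then $\Gamma$ consists of the segment $\sigma:=\Gamma\cap K$ from $x_-$ to $x_+$ and an arc $\alpha$ from $x_+$ to $x_-$. We move the base point along $\sigma$ to $x_-$.

**Step 2: a model twist along $C$.** Choose a smooth function $f$ with $f(p)=\max\{p,0\}$ for $|p|\ge\eta$. On $\{r\le4\eta\}$ the flow $(q,p,z)\mapsto(q+uf'(p),p,z)$ is Hamiltonian. We cut off its Hamiltonian within $Z$, denote the time-one map by $R$, and set $S:=R\circ T$. Then
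$$S(q,p,z)=(q+f'(p),p,z)\quad\text{on }\{r\le4\eta\}. \tag{4}$$
In particular, $S(K)=K$, and $S$ is the identity near $x_\pm$.

**Claim.** *The manifold $N:=W\setminus K$, the interior of $\alpha$, and $S|_N$ satisfy the hypotheses of Lemma 11.*

*Proof of the Claim.* We parametrize the interior of $\alpha$ by $\mathbb R$, in such a way that the two rays $\{|q|\ge1\}$ stay close to $x_\pm$.

The flow defining $R$ fixes $x_-$, so $S_*\gamma=T_*\gamma=\zeta\gamma$. By (4), the path $S\circ\sigma$ is homotopic to $\zeta\cdot\sigma$ with fixed endpoints. Hence $S\circ\alpha$ is homotopic to $\alpha$ in $W$. Since $C$ has codimension at least 3, the map $\pi_1(N)\to\pi_1(W)$ is an isomorphism. This gives (a).

Since $R$ is Hamiltonian, we have $\int_\Gamma(S^*\lambda-\lambda)=A$. On $Z\cap\{z=0\}$ the form $\lambda-(A+p)\,dq$ is exact. Therefore
$$\int_\sigma(S^*\lambda-\lambda)=\int_{-2\eta}^{2\eta}(A+p)f''(p)\,dp=A.$$
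Subtracting gives (b).

Since $S$ is symplectically isotopic to $T$, the loop $dS|_\Gamma$ has class $\mu$. It is the concatenation of the loops $dS|_\sigma$ and $dS|_\alpha$. Along $\sigma$ we have $dS=(B\circ S)\,U\,B^{-1}$, where $U$ is the shear with off-diagonal entry $f''(p)$. Scaling this entry to zero, we see that $dS|_\sigma$ has the same class as $B|_C$, namely $\mu$. This gives (c) and proves the Claim. ∎

Let $\chi$ be the diffeomorphism provided by Lemma 11, extended to $W$ by the identity. We define $\psi:=\chi^{-1}\circ R$. Then $T'=\chi^{-1}\circ S$ is the identity near $\alpha$, and it is given by (4) on $\{r\le2\eta+2\eta'\}$ for some $\eta'\in(0,\eta)$.

**Step 3: an invariant neighborhood.** We attach to $\{r\le2\eta+\eta'\}$ a thin 1-handle along $\alpha$ and round the corners. The result is a compact domain $D$ with smooth boundary that deformation retracts to $C\cup\Gamma$. The handle and the rounding can be kept away from the slab
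$$Z_0:=\{|p|\le\eta,\ r\le4\eta\},$$
because this compact set is disjoint from $\alpha$.

We choose $\beta$ to equal 1 exactly on $D$ and to decrease to 0 across a thin outer collar of $D$, with $\frac12$ as a regular value. We arrange that on $Z_0$ it is a function of $r$. If the handle and the collar are thin enough, then $T'$ is the identity on $\operatorname{supp}\beta\setminus Z_0$ and is given by (4) on $\operatorname{supp}\beta\cap Z_0$. The map (4) preserves $p$ and $r$. Hence $T'$ maps $\operatorname{supp}\beta$ onto itself and preserves $\beta$. This proves (i).

We have $W'=\operatorname{Int}D$. Let $O':=\{r<2\eta+\eta',\ p<-\eta\}$, with base point $x_-$. Let $\gamma'$ be the class of $\sigma\cdot\alpha$ and $\zeta'$ the class of $q\mapsto(q,-2\eta,0)$. Then $T'$ is the identity on $O'$, and
$$T'_*\gamma'=[(S\circ\sigma)\cdot\alpha]=\zeta'\gamma'\quad\text{in }\pi_1(W',x_-).$$
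Since $C\cup\Gamma$ is a wedge of two circles, (ii) follows. This proves Lemma 10. ∎

## 4. Proof of Lemma 8

In this section a *Hamiltonian* is a $C^1$-function $H:\mathbb C^n\to\mathbb R$ with globally Lipschitz gradient. For a loop $x(s)=\sum_jx_je^{2\pi ijs}$ in $E:=H^{1/2}(\mathbb R/\mathbb Z,\mathbb C^n)$ we define
$$\mathcal A_H(x):=\pi\sum_jj|x_j|^2+\int_0^1H(x(s))\,ds.$$
The first term is the symplectic area enclosed by $x$. The critical points of $\mathcal A_H$ are the 1-periodic solutions of $\dot x=-i\nabla H(x)$. We denote the set of critical values by $\operatorname{spec}(H)$.

We use the following terminology.

- $H$ is *invariant* iff $H(e^{is}z)=H(z)$ for all $s,z$.
- For integers $l<l'$, $H$ is *$(l,l')$-pinched* iff $H+\pi\nu|z|^2$ is concave for some $\nu>l$ and convex for some $\nu<l'$.
- $\mathcal H$ is the set of Hamiltonians $H$ for which $H+\frac\pi2|z|^2$ is constant outside a compact set.
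- A *family* is a map $u\mapsto H_u\in\mathcal H$ on a compact cube, such that $H_u+\frac\pi2|z|^2$ is continuous in $u$ for the uniform $C^1$-norm. It is *regular* iff $0\notin\operatorname{spec}(H_u)$ for all $u$.

The next lemma is proved in Appendix B.

**Lemma 13** (homology of a Hamiltonian).

(i) *The union of the spectra of the members of a family is compact.*

(ii) *If $H$ is invariant and $(0,2)$-pinched, then the critical points of $\mathcal A_H$ are the loops $e^{2\pi is}z$, where $z$ is a critical point of $\pi|z|^2+H(z)$.*

*Furthermore, every $H\in\mathcal H$ has a graded abelian group $\mathrm{HA}(H)$ with an endomorphism $\Delta$ of degree one, such that the following holds. All maps below commute with $\Delta$.*

(iii) **(monotonicity)** *For $H\le K$ there are functorial homomorphisms $\mathrm{HA}(K)\to\mathrm{HA}(H)$.*

(iv) **(transport)** *The groups of a regular family form a local system, compatibly with pullback of families. For regular families $H_u\le K_u$, the monotonicity maps form a morphism of local systems.*

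(v) *If $H\in\mathcal H$ is invariant and $(0,2)$-pinched, then*
$$\mathrm{HA}(H-b)\cong H_*\big(\{z\mid\pi|z|^2+H(z)<b\}\big)\quad\text{for all }b\in\mathbb R,$$
*and the monotonicity maps for increasing $b$ correspond to the inclusions.*

**Remark** (monotonicity and transport). If $H\le K$ and the segment between them is a regular family, then the monotonicity map equals the transport along this segment. In particular, it is an isomorphism. This follows from (iv) by comparing the segment with the constant family $K$. ◇

We now compute these groups for Hamiltonians adapted to $X_F$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals 1 on $[0,2]$ and 0 on $[3,\infty)$. We define $\rho_F(0):=0$ and
$$\rho_F(z):=\frac{\pi|z|^2}{1+\chi(\pi|z|^2)\,(F([z])-1)}.$$
As $F\to1$ in $C^2$, the Hessian of $\rho_F$ converges to $2\pi\,\mathrm{id}$, uniformly on $\mathbb C^n\setminus\{0\}$.

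Let $\mathcal G$ be the convex set of smooth nonincreasing functions $g:[0,\infty)\to\mathbb R$ such that

- $g$ is convex on $[0,1]$ and $g'(0)\le-\frac32$,
- $g'\ge-\frac12$ on $[1,\infty)$, with equality outside a compact set.

For $g\in\mathcal G$ we define
$$L_g(t):=\min_{0\le r\le1}\big(g(r)+tr\big).$$
This function is continuous, nondecreasing, and at most $g(0)$. It is strictly increasing on $[0,\frac32]$, since for $t<\frac32$ the minimum is not attained at $r=0$.

We fix $g_*\in\mathcal G$ with $g_*'(0)=-\frac32$, $g_*'=-\frac12$ on $[1,\infty)$, and $0\le rg_*''(r)\le\frac1{10}$. Such a function exists because $\int_0^1dr/r=\infty$. The Hessian of $g_*(\pi|z|^2)$ has the eigenvalues $2\pi g_*'$ and $2\pi(g_*'+2rg_*'')$, which lie in $2\pi[-\frac32,-\frac3{10}]$.

We may therefore choose $\mathcal V$ so that every $F\in\mathcal V$ satisfies the following.

- $|F-1|<\frac1{10}$.
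- The eigenvalues of the Hessian of $\rho_F$ lie in $2\pi[\frac9{10},\frac{11}{10}]$.
- $g_*\circ\rho_F$ is $(0,2)$-pinched.

Then $X_F=\{\rho_F<1\}$, we have $\rho_F=\pi|z|^2/F$ near $\overline{X_F}$, and $g\circ\rho_F\in\mathcal H$ for all $g\in\mathcal G$.

**Lemma 14** (radial Hamiltonians). *Let $F\in\mathcal V$. For $g\in\mathcal G$ and $t\in\mathcal R_F$ set $H_{g,t}:=g\circ\rho_F-L_g(t)$. Then $0\notin\operatorname{spec}(H_{g,t})$, and there are isomorphisms*
$$\mathrm{HA}(H_{g,t})\cong H_*(\Sigma_F^t)$$
*that commute with $\Delta$ and have the following properties.*

(i) *For $t\le t'$, the map $\mathrm{HA}(H_{g,t})\to\mathrm{HA}(H_{g,t'})$ corresponds to the inclusion. For all large $b$, the map $\mathrm{HA}(H_{g,t})\to\mathrm{HA}(g\circ\rho_F-b)$ is isomorphic to $H_*(\Sigma_F^t)\to H_*(\mathrm{pt})$.*

(ii) *Let $g$ run through a segment in $\mathcal G$, while $t$ varies continuously in an interval $J\subseteq\mathcal R_F$. Then transport corresponds to the identification of the groups $H_*(\Sigma_F^t)$, $t\in J$, by inclusions.*

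*Proof of Lemma 14.* Let $x$ be a critical point of $\mathcal A_{g\circ\rho_F}$. We show that its action differs from $L_g(t)$. The function $\rho_F$ has a constant value $r$ along $x$, and $x$ is a critical point of $\mathcal A_{-\tau\rho_F}$, where $\tau:=-g'(r)\ge0$.

If $r=0$, the action is $g(0)\ge L_g(\frac32)>L_g(t)$. Assume that $r>0$. For $0<\tau<\frac32$ the Hamiltonian $-\tau\rho_F$ is invariant and $(0,2)$-pinched. By Lemma 13(ii), $x(0)$ is then a nonzero critical point of $\pi|z|^2-\tau\rho_F$.

**Case** $\tau=0$: The loop is constant, and its action is $g(r)\le g(1)=L_g(0)<L_g(t)$.

**Case** $0<\tau\le\frac12$: The function $\pi|z|^2-\tau\rho_F$ is strictly convex, so $0$ is its only critical point. Hence this case does not occur.

**Case** $\tau>\frac12$: Then $r<1$. Since $\rho_F$ is 2-homogeneous on $X_F$, the action is $\tau r+g(r)=L_g(\tau)$. If this equals $L_g(t)$, then $\tau=t$, and $x(0)$ is a nonzero critical point of $\pi|z|^2(1-t/F([z]))$. Thus $t$ is a critical value of $F$, contrary to our assumption.

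This shows that $0\notin\operatorname{spec}(H_{g,t})$.

We next treat $g=g_*$ using Lemma 13(v). Consider $f:=\pi|z|^2+g_*\circ\rho_F$ on the ray through a unit vector $v$, parametrized by $r=\rho_F$. For $r\le1$ we have $f=F([v])r+g_*(r)$, which is convex and has positive derivative at $r=1$. For $r\ge1$ the function $f$ is increasing. Hence each sublevel set of $f$ meets the ray in an interval, and the minimum of $f$ on the ray is $L_{g_*}(F([v]))$.

It follows that the open set $\{f<L_{g_*}(t)\}$ omits the origin and projects radially onto $\Sigma_F^t$, with intervals as fibers. This projection is equivariant and is a homotopy equivalence. For large $b$ the set $\{f<b\}$ is star-shaped. This defines the isomorphisms for $g_*$ and proves (i) in that case.

For general $g$, set $g_u:=(1-u)g+ug_*$. We define the isomorphism by transport along the regular family $H_{g_u,t}$. By Lemma 13(i), the family $g_u\circ\rho_F-b$ is regular for large $b$. Hence (i) follows from Lemma 13(iv).

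In the situation of (ii), these families combine to a regular family over a square. Along the side $u=1$, transport is given by inclusions, by the remark after Lemma 13. Transport around the boundary of the square is the identity. This proves (ii) and Lemma 14. ∎

*Proof of Lemma 8.* Let $\varphi:X_F\to X_G$ be a symplectic embedding. We join the inclusion $\varphi_0$ to $\varphi_1=\varphi$ by a path of symplectic embeddings $\varphi_u:X_F\to\mathbb C^n$. For this we concatenate a path in $\mathrm{Sp}(2n)$ ending at $d\varphi(0)$, the maps $z\mapsto(\varphi(vz)-\varphi(0))/v$ for $v\in(0,1]$, and a path of translations.

The images of all these maps lie in one ball $\{\pi|z|^2<R\}$, where we take $R\ge3$. For $v\le\frac12$ this follows from a bound for $d\varphi$ on $\frac12\overline{X_F}$, and for $v\ge\frac12$ from the boundedness of $X_G$.

Choose a smooth function $w$ with $w=0$ on $[0,R]$, $-\frac12\le w'\le0$, and $w'=-\frac12$ outside a compact set. We define
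$$Q:=w(\pi|z|^2)=w\circ\rho_F=w\circ\rho_G.$$

For $a\in[\frac34,1)$, let $\mathcal P_a$ be the set of pairs $(h,k)$ of smooth, convex, nonincreasing functions $[0,\infty)\to[0,\infty)$ with support in $[0,1)$, such that
$$h(r),\,k(r)\ge2(a-r)\quad\text{for all }r,\qquad\varphi_*(h\circ\rho_F)\le k\circ\rho_G.$$
Here push-forwards are extended by zero. The set $\mathcal P_a$ is convex and decreases as $a$ increases. It is nonempty: we first choose $h$, and then a sufficiently large $k$, using that $\varphi_*(h\circ\rho_F)$ has compact support in $X_G$.

If $g$ is one of the functions $h+w$ and $k+w$, then $g\in\mathcal G$ and
$$at\le L_g(t)\le t\quad\text{for }t\in[0,2]. \tag{5}$$

Let $t\in\mathcal R_F\cap\mathcal R_G$. Choose $a$ so close to 1 that $J:=[t,t/a]\subseteq\mathcal R_F\cap\mathcal R_G$, and choose $(h,k)\in\mathcal P_a$. By (5), the equation $L_g(t_g)=t$ has a unique solution $t_g\in J$. Hence Lemma 14, together with the inclusions of sublevel sets over $J$, gives isomorphisms
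$$\mathrm{HA}(h\circ\rho_F+Q-t)\cong H_*(\Sigma_F^t),\qquad \mathrm{HA}(k\circ\rho_G+Q-t)\cong H_*(\Sigma_G^t). \tag{6}$$

Consider the family $H_u:=(\varphi_u)_*(h\circ\rho_F)+Q$. Its periodic orbits in $\varphi_u(X_F)$ are the images of those of $H_0$ in $X_F$. They have the same actions, since $X_F$ is contractible. The other periodic orbits in $\{\pi|z|^2\le R\}$ are constant and have action 0. Outside this ball $H_u$ does not depend on $u$. Hence $\operatorname{spec}(H_u)$ is independent of $u$, and the family $H_u-t$ is regular by Lemma 14.

We define $\Phi_t$ as the composition
$$H_*(\Sigma_G^t)\cong\mathrm{HA}(k\circ\rho_G+Q-t)\longrightarrow\mathrm{HA}(H_1-t)\cong\mathrm{HA}(H_0-t)\cong H_*(\Sigma_F^t) \tag{7}$$
of (6), the monotonicity map, and transport. It commutes with $\Delta$.

**Claim.** *The map $\Phi_t$ does not depend on $a$ or on $(h,k)\in\mathcal P_a$.*

*Proof of the Claim.* Since the sets $\mathcal P_a$ are nested, we may fix $a$. Let $(h,k)$ run through a segment in $\mathcal P_a$. Then $t_g$ varies continuously in $J$, and all Hamiltonians in (7), including $H_u-t$, form regular families. By Lemmas 13(iv) and 14(ii), every map in (7) is a morphism of local systems over the segment. The first and last of these systems are constant. This proves the Claim. ∎

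For $t\le t'$, the Claim allows us to compute $\Phi_t$ and $\Phi_{t'}$ with the same pair $(h,k)$. By Lemma 13(iii),(iv) and Lemma 14(i), these maps commute with the inclusions.

Finally, we replace $t$ in the three middle groups of (7) by a large number $b$. By Lemma 13(i), the segment from $k\circ\rho_G+Q-b$ to $H_1-b$ is regular. Its monotonicity map is therefore an isomorphism. By Lemma 14(i), it follows that $\Phi_t$ commutes with the two maps to $H_*(\mathrm{pt})$, up to an automorphism of $H_*(\mathrm{pt})$. If both sublevel sets are nonempty and connected, then $\Phi_t$ is thus an isomorphism in degree 0. This proves Lemma 8. ∎

## 5. The hypothesis on the dimension

For $n=1$, Theorems 4 and 5 are false, because planar convex domains are classified by their area.

For $n=2$ our method gives no answer, and Questions 2 and 3 remain open for convex domains. Lemma 8 holds in this dimension, but Lemma 7 has no analogue. Indeed, if $V'\subseteq V$ are sublevel sets of a function on $\mathbb{CP}^1$ at regular values, then $H_1(V,V')$ is torsion-free. The image of $H_1(V')$ is therefore a direct summand of $H_1(V)$, and the lattices (2) cannot occur.

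## Appendix A. Straightening a symplectomorphism along a line

*Proof of Lemma 11.* We write $\omega:=d\lambda$.

**Step 1: reduction to the case $S\circ\alpha=\alpha$.** Since $\dim N\ge4$, a generic homotopy as in (a) consists of embeddings $\alpha_u$, with $\alpha_0=\alpha$ and $\alpha_1=S\circ\alpha$. We take it to be constant for $u$ near 0 and 1. By (b), the function
$$e(u):=\int_{\mathbb R}(\alpha_u^*\lambda-\alpha^*\lambda)$$
vanishes near 0 and 1.

A small Darboux chart around $\alpha(2)$ meets all curves $\alpha_u$ in the same segment. We insert there a coil as in Remark 12, with $l$ large. We let $s(u)$ be a cutoff function that equals 1 on the support of $e$ and vanishes at 0 and 1, and we set $s'(u):=-e(u)/A_l$. After this change $e\equiv0$, and the isotopy is constant on $\{|q|\ge3\}$.

Differentiating the equation $e\equiv0$, we see that
$$h_u(q):=\int_{-\infty}^q\omega(\partial_u\alpha_u,\partial_q\alpha_u)$$
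vanishes for $|q|\ge3$. Using tubular neighborhoods, we choose a compactly supported time-dependent function $H_u$ that vanishes near $\alpha(\{|q|\ge4\})$ and satisfies
$$H_u\circ\alpha_u=h_u,\qquad dH_u=\omega(\partial_u\alpha_u,\cdot)\quad\text{at the points of }\alpha_u.$$
These two conditions are compatible by the definition of $h_u$. The Hamiltonian flow $\psi_u$ of $H_u$ satisfies $\psi_u\circ\alpha=\alpha_u$.

We replace $S$ by $\psi_1^{-1}\circ S$. This map fixes $\alpha$ pointwise and is the identity near $\alpha(\{|q|\ge4\})$. It still satisfies (c), as the homotopy $d(\psi_u^{-1}\circ S)\circ\alpha$ shows.

**Step 2: the germ along $\alpha$.** Choose coordinates $(q,p,z)\in\mathbb R\times\mathbb R\times\mathbb C^{m-1}$ near $\alpha(\mathbb R)$, in which $\omega=dp\wedge dq+\omega_{\rm st}$ and $\alpha$ is the $q$-axis. Let $\delta_u(q,p,z):=(q,u^2p,uz)$. The maps $S_u:=\delta_u^{-1}\circ S\circ\delta_u$, $u\in(0,1]$, are symplectic.

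Along the axis, $dS$ fixes $\partial_q$ and therefore preserves $dp$. By Taylor's theorem, the family $S_u$ extends smoothly to $u=0$, and
$$S_0(q,p,z)=\big(q,\ p+Q_q(z),\ L_qz\big),$$
where $L_q$ is linear and $Q_q$ is a quadratic form. A map of this form is symplectic if and only if
$$L_q\in\mathrm{Sp}(2m-2),\qquad Q_q(z)=\tfrac12\,\omega_{\rm st}\big((\partial_qL_q)z,\ L_qz\big).$$
We have $L_q=\mathrm{id}$ for $|q|\ge4$. Since $m\ge2$, the inclusion $\mathrm{Sp}(2m-2)\subseteq\mathrm{Sp}(2m)$ induces an isomorphism on $\pi_1$. By (c) the loop $L$ is therefore contractible. A contraction of $L$ joins $S_0$ to the identity through maps of the same form.

Altogether we obtain a smooth path of symplectic embeddings of a neighborhood of the axis, from the identity to $S$. These embeddings fix the axis pointwise and equal the identity near $\alpha(\{|q|\ge4\})$. The closed 1-forms generating this path vanish along the axis. Near the axis they thus have primitives that vanish on the axis and near $\alpha(\{|q|\ge4\})$.

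We multiply these primitives by a cutoff function that equals 1 near $\alpha([-5,5])$ and is supported in a thin compact tube. The time-one map of the resulting Hamiltonian agrees with $S$ near the axis. This proves Lemma 11. ∎

## Appendix B. The homology of a Hamiltonian

We use the saddle point reduction of Amann [Ama79], in the following form.

**Theorem 15** (saddle point reduction). *Let $\mathcal A$ be a function with Lipschitz gradient on an orthogonal sum $E^-\oplus E^0\oplus E^+$ of Hilbert spaces. Assume that for some $\varepsilon>0$ the function $\mathcal A+\varepsilon\|\cdot\|^2$ is concave on every translate of $E^-$, and $\mathcal A-\varepsilon\|\cdot\|^2$ is convex on every translate of $E^+$.*

*Then for every $x\in E^0$ the restriction of $\mathcal A$ to $x+E^-+E^+$ has a unique critical point $\xi(x)$, and $\xi$ is Lipschitz. The function $f:=\mathcal A\circ\xi$ is $C^1$ and satisfies $df(x)=d\mathcal A(\xi(x))|_{E^0}$ and*
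$$f(x)=\min_{y^+\in E^+}\max_{y^-\in E^-}\mathcal A(x+y^-+y^+)=\max_{y^-\in E^-}\min_{y^+\in E^+}\mathcal A(x+y^-+y^+). \tag{8}$$

*Proof of Lemma 13.* **Statement (i).** The periodic orbits of $H_u$ solve
$$-i\dot x-\pi x=-\nabla\big(H_u+\tfrac\pi2|z|^2\big)(x).$$
The operator on the left is invertible from $H^1$ to $L^2$, and the right-hand side is uniformly bounded. By the Arzelà–Ascoli theorem and the equation, the set of pairs $(u,x)$ is compact for the $C^1$-topology on loops. This proves (i).

**Reduction and statement (ii).** Let $E_j\subseteq E$ be the space of loops $e^{2\pi ijs}z$. If $H$ is $(l,l')$-pinched, then Theorem 15 applies to $\mathcal A_H$ with
$$E^-=\bigoplus_{j\le l}E_j,\qquad E^0=\bigoplus_{l<j<l'}E_j,\qquad E^+=\bigoplus_{j\ge l'}E_j.$$
This follows from the identity
$$\mathcal A_H(x)=\pi\sum_j(j-\nu)|x_j|^2+\int_0^1\big(H+\pi\nu|z|^2\big)(x(s))\,ds.$$
We denote the reduced function by $f_H=f_H^{l,l'}$. It is invariant under shifts of the loop parameter, and its set of critical values is $\operatorname{spec}(H)$. By (8), $H\le K$ implies $f_H\le f_K$.

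Let $H$ be invariant and $(0,2)$-pinched. For $x\in E_1$ the loop $\nabla H(x)$ lies in $E_1$. Hence $\xi(x)=x$ and
$$f_H^{0,2}(e^{2\pi is}z)=\pi|z|^2+H(z). \tag{9}$$
This proves (ii).

**Definition of the groups.** Let $H\in\mathcal H$. Consider the sequence of pairs
$$(l,l')=(0,2),\ (-1,2),\ (-1,3),\ (-2,3),\ \dots$$
From some term on, $H$ is $(l,l')$-pinched. The gradient of $f_H$ is then Lipschitz, and it is the sum of an invertible linear map and a bounded map. Thus $f_H$ satisfies the Palais–Smale condition. Consequently,
$$\{f_H<b\}\subseteq\{f_H<b'\}\ \text{ is a homotopy equivalence if }\ [b,b']\cap\operatorname{spec}(H)=\emptyset. \tag{10}$$
We choose $C>0$ with $\operatorname{spec}(H)\subseteq(-C,\infty)$ and define
$$\mathrm{HA}_*(H):=H_{*+2n|l|}\big(\{f_H^{l,l'}<0\},\ \{f_H^{l,l'}<-C\}\big).$$
The endomorphism $\Delta$ comes from the shift action. By (10) the group does not depend on $C$.

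We identify the groups for consecutive pairs $(l,l')$ as follows. Let $f$ on $E^0$ and $\tilde f$ on $E^0\oplus E_j$ be the two reduced functions.

**Case** $j=l'$: By (8), $\tilde f(x,\cdot)$ is uniformly strongly convex, with minimum $f(x)$. The projection $\{\tilde f<b\}\to\{f<b\}$ has convex fibers, and the minimum points form a continuous section. It is thus a homotopy equivalence. We use the induced isomorphism.

**Case** $j=l$: By (8), $\tilde f(x,\cdot)$ is uniformly strongly concave, with maximum $f(x)$. The maximum point $v(x)$ is continuous in $x$. We send a relative cycle $\kappa$ for $f$ to $\kappa\times D$, where $D\subseteq E_j$ is a sufficiently large ball about the origin. This is a relative cycle for $\tilde f$, and its class does not depend on $D$.

To see that this map is an isomorphism, consider the open sets
$$Y_b:=\{(x,v)\mid f(x)<b\ \text{ or }\ v\ne v(x)\}\ \supseteq\ \{\tilde f<b\}.$$
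Dilating the fibers about $v(x)$ by factors at least 1 preserves both sets, and eventually pushes every compact subset of $Y_b$ into $\{\tilde f<b\}$. The inclusion is therefore an isomorphism on homology. By excision and a translation of the fibers, $H_*(Y_0,Y_{-C})$ is the homology of
$$\big(\{f<0\},\{f<-C\}\big)\times\big(E_j,E_j\setminus\{0\}\big).$$
Under these identifications our map is the Künneth isomorphism.

In both cases the isomorphism commutes with the inclusions of sublevel sets for $H\le K$. It also commutes with $\Delta$. In the second case this holds because $\Delta[D]\in H_{2n+1}(D,\partial D)=0$.

**Statements (iii) and (v).** The inclusions of sublevel sets define the monotonicity maps. Statement (v) follows from (9), since for $H\in\mathcal H$ that function is bounded below.

**Statement (iv).** Let $H_u$ be a regular family. By (i) there is $\delta>0$ such that no $\operatorname{spec}(H_u)$ meets $[-2\delta,2\delta]$. By (10), the monotonicity maps
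$$\mathrm{HA}(H_u)\to\mathrm{HA}(H_u-\delta)\to\mathrm{HA}(H_u-2\delta)$$
are isomorphisms. If $\sup|H_u-H_v|<\delta$, we define $\Pi_{vu}$ as the composition
$$\mathrm{HA}(H_u)\to\mathrm{HA}(H_v-\delta)\cong\mathrm{HA}(H_v).$$
For nearby $u,v$ this map does not depend on $\delta$, and $\Pi_{uu}=\mathrm{id}$.

We have $\Pi_{wv}\circ\Pi_{vu}=\Pi_{wu}$ whenever all three maps are defined. Indeed, after composing with the isomorphism to $\mathrm{HA}(H_w-2\delta)$, both sides become the monotonicity map. The maps $\Pi_{vu}$ thus define a local system, compatibly with pullback.

Let $H_u\le K_u$ be regular families, and choose one $\delta$ for both. For nearby $u,v$, transport and monotonicity give two maps $\mathrm{HA}(K_u)\to\mathrm{HA}(H_v)$. After composing with the isomorphism to $\mathrm{HA}(H_v-\delta)$, both become the monotonicity map. Hence they agree. This proves (iv) and Lemma 13. ∎
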